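\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\len}[1]{\lvert #1 \rvert}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Periods of sup-norm nonexpansive maps]{Periods of sup-norm nonexpansive maps: a proof of Nussbaum's $2^n$ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T$ be a self-map of a subset of $\bbR^n$ which is nonexpansive for the supremum norm. We prove that every periodic point of $T$ has period at most $2^n$. This bound is optimal and was conjectured by Nussbaum in 1990. It also holds for joint periodic orbits of commuting maps, and it drops to $2^{n-k}$ if $T$ increases supports in $k$ of the coordinates.

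The proof regards a periodic orbit as an abelian group with an invariant metric. We change this metric so that the triangle inequality is an equality as rarely as possible. The group elements then have supports which behave like those of vectors in $\ell^1$, and by comparing supports we map the group injectively into the vertices of the $n$-cube.
\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Motivation}

The powers of a stochastic matrix are asymptotically periodic. Remarkably, this needs neither linearity nor positivity. Let $\ell_\infty^n$ be $\bbR^n$ with the supremum norm, let $X \subseteq \ell_\infty^n$ be closed, and let $T: X \to X$ be \emph{nonexpansive}, that is, $\norm{Tu-Tv} \le \norm{u-v}$ for all $u,v \in X$. Then every bounded orbit of $T$ converges to a periodic orbit \cite{Weller, Nussbaum, Sine}.

This fact underlies much of nonlinear Perron--Frobenius theory \cite{LN}. It applies to the dynamic programming operators of Markov decision processes and zero-sum games and, after taking logarithms, to order-preserving subhomogeneous maps on the open positive orthant. It leaves open how long the periodic orbits can be.

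\subsection*{The periods of nonexpansive maps}

The $2^n$ vertices of the unit cube have mutual distance $1$, so every permutation of them is nonexpansive. Nussbaum \cite{Nussbaum} conjectured that no longer period is possible; see also \cite[Chapter~4]{LN}. We prove his conjecture.

\begin{theorem}\label{thm:main}
Let $X \subseteq \ell_\infty^n$ and let $T: X \to X$ be nonexpansive. Then every periodic point of $T$ has period at most $2^n$. Conversely, each of the numbers $1, \dots, 2^n$ is the period of a periodic point of some nonexpansive map on $\ell_\infty^n$.
\end{theorem}

Our proof resembles an argument that Gl\"uck \cite{Glueck} used to rule out periodic orbits of positive linear operators. He passes to the reversible part of the operator, which has a lattice structure of its own. There he reaches a contradiction by comparing the supports of positive and negative parts, which must be disjoint.

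For a nonexpansive map, a periodic orbit takes the place of the reversible part. It carries no lattice structure, so supports have to be constructed first; this is Lemma~\ref{lem:supports}. After that, each coordinate singles out ascending and descending directions at each point of the orbit. These have disjoint supports, and comparing them gives the bound. We adapt the hypothesis of Theorem~\ref{thm:partial} below from \cite{Glueck}, but use none of its theorems.

\subsection*{Maps that partially increase supports}

The operators in \cite{Glueck} satisfy conditions such as $\supp(Tf) \supseteq \supp f$ for all $f \ge 0$. For a matrix this says that the diagonal entries are non-zero. Our second result shows that each coordinate with a nonlinear version of this property halves the largest possible period.

\begin{theorem}\label{thm:partial}
Let $X \subseteq \ell_\infty^n$, let $T: X \to X$ be nonexpansive and let $S \subseteq \{1,\dots,n\}$. Assume that all $u,v \in X$ satisfy, with $r := \norm{u-v}$,
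\begin{align}\label{eq:increase}
	\supp\big(r\one - (Tu-Tv)\big) \supseteq S \cap \supp\big(r\one - (u-v)\big).
\end{align}
Then every periodic point of $T$ has period at most $2^{n-\#S}$. This bound is optimal for all $n$ and $S$.
\end{theorem}

Both vectors in~\eqref{eq:increase} have non-negative entries. For a row stochastic matrix $T$, the first is the image of the second under $T$, so~\eqref{eq:increase} holds if $T_{ii} > 0$ for all $i \in S$.

\subsection*{Organization of the article}

Section~\ref{sec:groups} proves a version of Theorem~\ref{thm:main} for arbitrary finite abelian groups. Section~\ref{sec:partial} deals with Theorem~\ref{thm:partial}. Each of them ends with consequences for the iterates of $T$. The proofs of the two theorems are self-contained.

\subsection*{Related literature}

Asymptotic periodicity was discovered by Akcoglu and Krengel \cite{AK} for the $\ell^1$-norm and extended to polyhedral norms by Weller \cite{Weller}. Upper bounds for the periods in $\ell_\infty^n$ are due, among others, to Nussbaum \cite{Nussbaum}, Sine \cite{Sine}, Blokhuis and Wilbrink \cite{BW}, who obtained $(2n)^n$, and Martus \cite{Martus}, who obtained $n!\,2^n$. Lyons and Nussbaum \cite{LyN} studied the problem in terms of transitive abelian groups of isometries and proved the conjecture for $n \le 3$.

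The best general bound we know of is $\max_k 2^k \binom{n}{k}$, due to Lemmens and Scheutzow \cite{LS}. It has the order $3^n/\sqrt{n}$. To our knowledge the conjecture was open for every $n \ge 4$.

Several ingredients of our proof are known. Additive chains are a standard tool in this subject. Lemmens and Scheutzow extend them to extreme pairs, as we do in Lemma~\ref{lem:extreme}, and encode each point of an orbit by one of three symbols per coordinate. Lemma~\ref{lem:move} is a basic property of the injective hull of Isbell \cite{Isbell} and Dress \cite{Dress}. The new steps are the construction of supports and their use to get by with two symbols.

When $S$ contains all coordinates, Theorem~\ref{thm:partial} is elementary and close to the convergence theorems for order-preserving maps of type~K in \cite{Jiang, Lins}.

\subsection*{Length functions and tight coordinates}

Let $\Gamma$ be a finite abelian group, written additively. A \emph{length function} on $\Gamma$ is a map $\len{\,\cdot\,}: \Gamma \to [0,\infty)$ which vanishes only at $0$ and satisfies $\len{0} = 0$, $\len{-a} = \len{a}$ and $\len{a+b} \le \len{a} + \len{b}$. An \emph{embedding} of it into $\ell_\infty^n$ is a map $F = (F_1,\dots,F_n): \Gamma \to \ell_\infty^n$ with
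\[
	\norm{F(x)-F(y)} = \len{x-y} \qquad \text{for all } x,y \in \Gamma.
\]
A coordinate $i$ is \emph{tight} for a pair $\{x,y\}$ of distinct elements if $\len{F_i(x)-F_i(y)} = \len{x-y}$. Every pair has a tight coordinate.

We call $x_0,\dots,x_k$ an \emph{additive chain} if $\len{x_k-x_0} = \sum_{j=1}^k \len{x_j - x_{j-1}}$. Suppose that $i$ is tight for the two ends of such a chain. Each increment of $F_i$ is at most the length of the corresponding step, so there is one sign $\sigma \in \{-1,1\}$ with
\begin{align}\label{eq:chain}
	F_i(x_l) - F_i(x_j) = \sigma \len{x_l - x_j} \qquad \text{for all } 0 \le j \le l \le k.
\end{align}

\subsection*{Notational conventions}

By \emph{period} we always mean the minimal period. We write $\#A$ for the cardinality of a set $A$, and $1_A$ for its indicator function. The vector $\one \in \bbR^n$ has all entries equal to $1$, and $\supp u := \{i : u_i \ne 0\}$ for $u \in \bbR^n$.

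\section{Abelian groups in $\ell_\infty^n$}\label{sec:groups}

\subsection{The periods}

We will obtain Theorem~\ref{thm:main} from the following statement, in which no map $T$ appears.

\begin{theorem}\label{thm:group}
Let $\Gamma$ be a finite abelian group. If some length function on $\Gamma$ has an embedding into $\ell_\infty^n$, then $\#\Gamma \le 2^n$.
\end{theorem}

We postpone its proof and first translate it into dynamical terms.

\begin{corollary}\label{cor:commuting}
Let $X \subseteq \ell_\infty^n$, let $T_1,\dots,T_m: X \to X$ be commuting nonexpansive maps, and let $u \in X$ be periodic for each of them. Then the set $A := \{T_1^{k_1} \cdots T_m^{k_m} u : k_1,\dots,k_m \ge 0\}$ has at most $2^n$ elements.
\end{corollary}

\begin{proof}
Let $p_j$ be the period of $u$ under $T_j$. As the maps commute, $T_j^{p_j}$ is the identity on $A$. Hence $A$ is finite and $T_j$ permutes it. This permutation is isometric, since
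\[
	\norm{v-w} = \norm{T_j^{p_j}v - T_j^{p_j}w} \le \norm{T_jv - T_jw} \le \norm{v-w} \qquad (v,w \in A).
\]
So the maps $T_j|_A$ generate an abelian group $\Gamma$ of isometries which acts transitively on $A$. An element of $\Gamma$ that fixes $u$ fixes all of $A$. Therefore $F(g) := g(u)$ is a bijection from $\Gamma$ to $A$. It is an embedding of the length function $\len{g} := \norm{g(u)-u}$, so Theorem~\ref{thm:group} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The bound is the case $m=1$ of the corollary. Now let $1 \le p \le 2^n$, choose a set $A \subseteq \{0,1\}^n$ with $p$ elements, and let $\pi$ permute $A$ cyclically. Then $\pi$ is an isometry of $A$, and $(Tu)_i := \min_{a \in A} \big(\pi(a)_i + \norm{u-a}\big)$ defines a nonexpansive extension of $\pi$ to $\ell_\infty^n$.
\end{proof}

The proof of Theorem~\ref{thm:group} needs four lemmas. From now on, let $\Gamma \ne \{0\}$ be a finite abelian group. Given a length function, we call two non-zero elements $a,b$ \emph{opposite}, and write $a \perp b$, if
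\[
	\len{a-b} = \len{a} + \len{b}.
\]
This relation is symmetric and irreflexive, and $a \perp b$ implies $-a \perp -b$. A non-zero element is \emph{extreme} if nothing is opposite to it. For instance, every element of maximal length is extreme. If $a$ is extreme, then so is $-a$.

\begin{lemma}\label{lem:extreme}
If $a \ne 0$ is not extreme, then there is $b \perp a$ such that $a-b$ is extreme.
\end{lemma}

\begin{proof}
Choose $b \perp a$ of maximal length, and suppose that $h \perp a-b$. Then
\[
	\len{a} + \len{b} + \len{h} = \len{a-b-h} \le \len{a} + \len{b+h} \le \len{a} + \len{b} + \len{h}.
\]
So $\len{b+h} > \len{b}$ and $b+h \perp a$, contrary to the choice of $b$.
\end{proof}

The next lemma produces new length functions without raising the dimension.

\begin{lemma}\label{lem:move}
Let $F$ be an embedding of a length function into $\ell_\infty^n$. Let $f: \Gamma \to \bbR$ satisfy $f(z) + f(z') \ge \len{z-z'}$ for all $z,z'$, and assume that for each $z$ there is a $z'$ for which equality holds. Put
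\[
	\len{g}' := \max_{z \in \Gamma} \len{f(z) - f(z-g)}.
\]
Then $\len{g}' \le \len{g}$ for all $g$, and there is a map $G: \Gamma \to \ell_\infty^n$ with $\norm{G(x)-G(y)} = \len{x-y}'$ for all $x,y$.
\end{lemma}

\begin{proof}
Define $G_i(x) := \min_{z} \big(F_i(z) + f(z-x)\big)$. For all $z,z'$ we have
\[
	F_i(z') + f(z'-x) \ge F_i(z) - \len{z-z'} + f(z'-x) \ge F_i(z) - f(z-x).
\]
Hence $\norm{G(x) - F(z)} \le f(z-x)$. Given $x$ and $z$, choose $z'$ with $f(z-x) + f(z'-x) = \len{z-z'}$. Then
\[
	\len{z-z'} \le \norm{G(x)-F(z)} + \norm{G(x)-F(z')} \le \len{z-z'},
\]
and so
\begin{align}\label{eq:distance}
	\norm{G(x) - F(z)} = f(z-x) \qquad \text{for all } x,z \in \Gamma.
\end{align}
The definition of $G$ gives $\norm{G(x)-G(y)} \le \max_z \len{f(z-x) - f(z-y)} = \len{x-y}'$. The reverse inequality follows from~\eqref{eq:distance} and the triangle inequality. Finally, \eqref{eq:distance} with $x=0$ yields $\len{f(z)-f(z-g)} \le \norm{F(z)-F(z-g)} = \len{g}$.
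\end{proof}

We now say what we mean by supports in a group.

\begin{definition}
A \emph{support map} for a length function on $\Gamma$ assigns to each $a \in \Gamma$ a subset $\supp a$ of a finite non-empty set $\Omega$ such that the following holds for all $a,b \in \Gamma$:
\begin{enumerate}[label=(S\arabic*)]
	\item $\supp(-a) = \supp a$, and this set is empty if and only if $a = 0$.
	\item $\len{a-b} = \len{a} + \len{b}$ if and only if $\supp a \cap \supp b = \emptyset$. In this case, $\supp(a-b) = \supp a \cup \supp b$.
	\item The complement of $\supp a$ in $\Omega$ is the support of an element of $\Gamma$.
\end{enumerate}
\end{definition}

By (S1), the conclusions in (S2) also hold for $a+b$ if $a$ and $b$ have disjoint supports. The model case is a product of non-trivial groups, where $\len{a}$ counts the non-zero components of $a$. The usual word length on $\bbZ/4\bbZ$ has no support map, since $1 \perp -1$. The central point of the proof is that such obstructions can always be removed.

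\begin{lemma}\label{lem:supports}
Assume that some length function on $\Gamma$ has an embedding into $\ell_\infty^n$. Among all those that have one, choose $\len{\,\cdot\,}$ with the smallest number of opposite pairs. Then $\len{\,\cdot\,}$ has a support map.
\end{lemma}

\begin{proof}
Call $C \subseteq \Gamma \setminus \{0\}$ \emph{independent} if no two of its elements are opposite, and let $\Omega$ be the set of all inclusion-maximal independent sets. Each $C \in \Omega$ contains all extreme elements. Our aim is to show that each $C \in \Omega$ satisfies
\begin{align}\label{eq:rigid}
	C = -C \qquad \text{and} \qquad 1_C(a-b) = 1_C(a) + 1_C(b) \quad \text{whenever } a \perp b.
\end{align}

\emph{Step 1: a perturbation.} Fix $C \in \Omega$. Put $\delta(a,b) := \len{a} + \len{b} - \len{a-b} \ge 0$, and choose $\varepsilon > 0$ such that all non-zero values of $\delta$ exceed $8\varepsilon$. Taking $a=b$ shows that $\len{a} > 4\varepsilon$ for $a \ne 0$. Define
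\[
	f(z) :=
	\begin{cases}
		\len{z} - \varepsilon & \text{if } z \in C, \\
		\len{z} + \varepsilon & \text{if } z \notin C.
	\end{cases}
\]
We check the assumptions of Lemma~\ref{lem:move}. The inequality $f(z) + f(z') \ge \len{z-z'}$ is clear if $\delta(z,z') \ne 0$. If $\delta(z,z') = 0$, then either $z \perp z'$ or one of the two elements is $0$. So at most one of them lies in $C$, and the inequality holds again.

To get equality for $z \in C$, take $z' = 0$. For $z = 0$, take any $z' \in C$. For every other $z$, the maximality of $C$ provides $z' \in C$ with $z' \perp z$. Let $\len{\,\cdot\,}'$ be the function given by Lemma~\ref{lem:move}.

\emph{Step 2: the new lengths.} Let $g \ne 0$ and $z \in \Gamma$. We have
\[
	\len{g} - \big\lvert \len{z} - \len{z-g} \big\rvert = \min\{\delta(g,g-z),\, \delta(g,z)\}.
\]
If this number is non-zero, then $\len{f(z)-f(z-g)} < \len{g} - 6\varepsilon$. If it is zero, as it is for $z=g$, then $\len{f(z)-f(z-g)}$ equals $\len{g}$ or $\len{g} \pm 2\varepsilon$. Since $\len{g}' \le \len{g}$, there is a set $B \subseteq \Gamma \setminus \{0\}$ such that
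\[
	\len{g}' = \len{g} - 2\varepsilon \, 1_B(g) \qquad \text{for all } g \in \Gamma.
\]
In particular, $\len{g}' > 0$ for $g \ne 0$. So by Lemma~\ref{lem:move}, $\len{\,\cdot\,}'$ is a length function with an embedding into $\ell_\infty^n$. It follows that $B = -B$.

If $0 \ne g \notin C$, then $f(g) - f(0) = \len{g}$. Hence $B \subseteq C$. If $g$ is extreme, then the above minimum vanishes only for $z=g$ and $z=0$. Both choices give $\len{f(z)-f(z-g)} = \len{g} - 2\varepsilon$, because $\pm g \in C$. Hence $B$ contains all extreme elements.

\emph{Step 3: minimality.} Passing to $\len{\,\cdot\,}'$ lowers each value of $\delta$ by at most $4\varepsilon$, so it creates no new opposite pair. By the choice of $\len{\,\cdot\,}$ it cannot destroy one. Thus
\[
	1_B(a-b) = 1_B(a) + 1_B(b) \qquad \text{whenever } a \perp b.
\]
Suppose that $a \in C \setminus B$. Then $a$ is not extreme, and Lemma~\ref{lem:extreme} gives $b \perp a$ such that $a-b$ is extreme. So $a-b \in B$, and the last formula forces $b \in B \subseteq C$. This contradicts the independence of $C$. Hence $B = C$, which proves~\eqref{eq:rigid}.

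\emph{Step 4: the supports.} Define $\supp a := \{C \in \Omega : a \in C\}$. Every independent set extends to a maximal one. So non-zero elements have non-empty supports, and two non-zero elements are opposite if and only if their supports are disjoint. Together with~\eqref{eq:rigid} this gives (S1) and (S2).

The extreme elements have support $\Omega$, which gives (S3) if $a$ is zero or extreme. For every other $a$, the element $b$ from Lemma~\ref{lem:extreme} has support $\Omega \setminus \supp a$, by (S2).
\end{proof}

For any support map, the family $\calS := \{\supp a : a \in \Gamma\}$ contains $\emptyset$ and is closed under complements $s \mapsto s^c$ and under disjoint unions. A non-empty member of $\calS$ is \emph{composite} if it is the union of two disjoint non-empty members, and an \emph{atom} otherwise. Fix a point $\omega \in \Omega$. We call $s \in \calS$
\begin{itemize}
	\item \emph{exceptional} if $s$ and $s^c$ are both atoms;
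	\item \emph{small} if $s = \emptyset$, or if $s^c$ is composite and, in addition, $s$ is an atom or $\omega \notin s$.
\end{itemize}

\begin{lemma}\label{lem:small}
Let $s,t \in \calS$ with $t \ne \emptyset$.
\begin{enumerate}[label=\upshape(\alph*)]
	\item The sets $s$ and $s^c$ are not both small.
	\item If $t$ is not exceptional, then $t^c$ is the union of two disjoint small sets.
	\item If $t$ is exceptional and $s$ is non-empty and disjoint from $t$, then $s = t^c$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The set $\Omega$ is not small, so we may assume that $s$ and $s^c$ are non-empty. If both were small, then both would be composite, and neither could contain $\omega$.

(b) If $t^c$ is empty, take $\emptyset$ twice. If $t^c$ is an atom, then $t$ is composite, and we take $t^c$ and $\emptyset$. Otherwise, $t^c$ is a disjoint union of at least two atoms. Let $s_1$ be the one that contains $\omega$, or any one of them if $\omega \in t$. Let $s_2$ be the union of the others. Then $s_1^c = t \cup s_2$ and $s_2^c = t \cup s_1$ are composite, $s_1$ is an atom, and $\omega \notin s_2$. So $s_1$ and $s_2$ are small.

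(c) The atom $t^c$ is the disjoint union of $s$ and $(s \cup t)^c \in \calS$, so the latter set is empty.
\end{proof}

With these tools we can treat length functions that have supports.

\begin{theorem}\label{thm:with-supports}
If a length function on $\Gamma$ has a support map and an embedding $F$ into $\ell_\infty^n$, then $\#\Gamma \le 2^n$.
\end{theorem}

\begin{proof}
\emph{Step 1: labels.} We give each unordered pair $\{x,y\}$ of distinct elements one of its tight coordinates as a \emph{label}. Put $t := \supp(y-x)$; by (S1), this does not depend on the order of $x$ and $y$.

If $t$ is exceptional, the label is the smallest tight coordinate of the pair if $\omega \in t$, and the largest one if $\omega \notin t$.

If $t$ is not exceptional, use Lemma~\ref{lem:small}(b) to choose $b_x, b_y \in \Gamma$ whose supports are small, disjoint, and have union $t^c$. By (S1) and (S2),
\begin{align}\label{eq:four}
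	x + b_x, \quad x, \quad y, \quad y + b_y
\end{align}
is an additive chain. As the label we take a tight coordinate for its two ends. By~\eqref{eq:chain}, it is also tight for $\{x,y\}$.

\emph{Step 2: no point lies between two pairs with the same label.} Suppose that $\{x,y\}$ and $\{x,y'\}$ both have label $i$ and that
\[
	F_i(y') < F_i(x) < F_i(y).
\]
Call $a \in \Gamma$ \emph{ascending} if $F_i(x+a) = F_i(x) + \len{a}$, and \emph{descending} if $F_i(x+a) = F_i(x) - \len{a}$. If $a$ is ascending and $b$ is descending, then
\[
	\len{a-b} \ge F_i(x+a) - F_i(x+b) = \len{a} + \len{b},
\]
so $a$ and $b$ have disjoint supports by (S2). In particular, this applies to $g := y-x$ and $g' := y'-x$.

Assume first that neither $\supp g$ nor $\supp g'$ is exceptional. Apply~\eqref{eq:chain} to the chain~\eqref{eq:four}. It shows that $b_x$ is descending and that $g + b_y$ is ascending. Their supports are a small set $s$ and its complement $s^c$, respectively. In the same way, the chain for $\{x,y'\}$ gives an ascending element with a small support $s'$ and a descending element with support $(s')^c$. Hence
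\[
	s \cap s' = \emptyset \qquad \text{and} \qquad s^c \cap (s')^c = \emptyset.
\]
So $s' = s^c$, which contradicts Lemma~\ref{lem:small}(a).

Now assume that one of $\supp g$ and $\supp g'$ is exceptional. By Lemma~\ref{lem:small}(c) they are complements of each other. So both are exceptional, and exactly one of them contains $\omega$. Thus $i$ is the smallest tight coordinate of one of our two pairs and the largest tight coordinate of the other. It is therefore the only coordinate that is tight for both.

However, $\len{g+g'} = \len{g} + \len{g'}$ by (S1) and (S2). So
\[
	x,\ y,\ x+g+g' \qquad \text{and} \qquad x,\ y',\ x+g+g'
\]
are additive chains. Let $j$ be tight for their common ends. By~\eqref{eq:chain}, $j$ is tight for $\{x,y\}$ and for $\{x,y'\}$, and the numbers $F_j(y) - F_j(x)$ and $F_j(y') - F_j(x)$ have the same sign. Hence $j \ne i$, and we again have a contradiction.

\emph{Step 3: counting.} Define $c: \Gamma \to \{0,1\}^n$ by setting $c_i(x) := 1$ if and only if some pair $\{x,y'\}$ has label $i$ and satisfies $F_i(y') < F_i(x)$. Consider any pair $\{x,y\}$, let $i$ be its label, and name its elements so that $F_i(x) < F_i(y)$. Then $c_i(y) = 1$ by definition, while $c_i(x) = 0$ by Step~2. So $c$ is injective.
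\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:group}]
We may assume that $\Gamma \ne \{0\}$. Lemma~\ref{lem:supports} provides a length function on $\Gamma$ which has both a support map and an embedding into $\ell_\infty^n$. Theorem~\ref{thm:with-supports} now gives $\#\Gamma \le 2^n$.
\end{proof}

Commutativity is essential, as the following standard example shows.

\begin{example}
The signed permutations of the coordinates act transitively and isometrically on the set of vectors in $\{-1,0,1\}^n$ with exactly $k$ non-zero entries. This set has $2^k \binom{n}{k}$ elements. For $n=3$ and $k=2$ we get $12 > 2^3$ points.
\end{example}

\subsection{Long-term behaviour}

We combine Theorem~\ref{thm:main} with the following known result \cite{Weller, Nussbaum, Sine}; see also \cite[Chapter~4]{LN}.

\begin{theorem}\label{thm:known}
Let $X \subseteq \ell_\infty^n$ be closed and let $T: X \to X$ be nonexpansive with a bounded orbit. For each $u \in X$ there is a periodic point $v \in X$, of period $p$ say, such that $T^{kp}u \to v$ as $k \to \infty$.
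\end{theorem}

Let $K$ be a closed polyhedral cone which has non-empty interior and contains no line, and let the functionals $\psi_1,\dots,\psi_m$ define its facets. Recall that \emph{Thompson's metric} on the interior of $K$ is $d(u,v) = \max_i \len{\log \psi_i(u) - \log \psi_i(v)}$.

\begin{corollary}
Let $M$ be one of the following metric spaces:
\begin{enumerate}[label=\upshape(\alph*)]
	\item a real normed space whose unit ball is a polytope with $2m$ facets;
	\item the interior of a cone $K$ as above with $m$ facets, with Thompson's metric.
\end{enumerate}
Let $X \subseteq M$ be closed and let $T: X \to X$ be nonexpansive with a bounded orbit. Then for each $u \in X$ there is $p \in \{1,\dots,2^m\}$ such that $T^{kp}u$ converges as $k \to \infty$.
\end{corollary}

\begin{proof}
In both cases $M$ is complete and embeds isometrically into $\ell_\infty^m$. In~(a), use one functional for each pair of opposite facets; in~(b), use the functions $\log \psi_i$. The image of $X$ is closed, so Theorems~\ref{thm:known} and~\ref{thm:main} apply.
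\end{proof}

By Theorem~\ref{thm:main}, the number $2^m$ cannot be lowered for $\ell_\infty^m$, nor for the open positive orthant in $\bbR^m$.

\section{Maps that partially increase supports}\label{sec:partial}

\subsection{The periods}

Along a periodic orbit, supports that increase have to be constant. We use this to show that the coordinates in $S$ can be discarded.

\begin{proof}[Proof of Theorem~\ref{thm:partial}]
Let $u$ have period $p \ge 2$, put $\Gamma := \bbZ/p\bbZ$, and let $F(x) := T^x u$. As in the proof of Corollary~\ref{cor:commuting}, $F$ is an embedding of the length function $\len{g} := \norm{T^g u - u}$. Fix $g \ne 0$ and consider the non-negative vectors
\[
	w_x := \len{g} \one - \big(F(x+g) - F(x)\big) \qquad (x \in \Gamma).
\]
By~\eqref{eq:increase} we have $S \cap \supp w_{x+1} \supseteq S \cap \supp w_x$ for all $x$. Going once around the cycle shows that $S \cap \supp w_x$ does not depend on $x$. Since $\sum_{x} w_x = p \len{g} \one$ has full support, this set equals $S$.

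Thus $F_i(x+g) - F_i(x) < \len{g}$ for all $i \in S$, all $x$ and all $g \ne 0$. So no coordinate in $S$ is tight for any pair. Deleting these coordinates leaves an embedding into $\ell_\infty^{n-\#S}$, and Theorem~\ref{thm:group} gives $p \le 2^{n-\#S}$.

For optimality, let $T$ act as the identity on the coordinates in $S$. On the remaining coordinates let it act as a nonexpansive map with a point of period $2^{n-\#S}$, which exists by Theorem~\ref{thm:main}. Then $T$ is nonexpansive and satisfies~\eqref{eq:increase}.
\end{proof}

\subsection{Long-term behaviour}

A natural source of condition~\eqref{eq:increase} is an iteration in which only some of the coordinates are damped.

\begin{corollary}
Let $R: \ell_\infty^n \to \ell_\infty^n$ be nonexpansive, let $\lambda_1,\dots,\lambda_n \in [0,1]$, and define
\[
	(Tu)_i := (1-\lambda_i) u_i + \lambda_i (Ru)_i.
\]
Let $m$ be the number of indices with $\lambda_i = 1$. If $T$ has a bounded orbit, then for each $u$ there is $p \in \{1,\dots,2^m\}$ such that $T^{kp}u$ converges as $k \to \infty$.
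\end{corollary}

\begin{proof}
Each component of $T$ is a convex combination of $1$-Lipschitz functions, so $T$ is nonexpansive. With $r := \norm{u-v}$ we have
\[
	r - (Tu-Tv)_i \ge (1-\lambda_i)\big(r - (u-v)_i\big).
\]
Hence~\eqref{eq:increase} holds for $S := \{i : \lambda_i < 1\}$, and the claim follows from Theorems~\ref{thm:known} and~\ref{thm:partial}.
\end{proof}

\end{document}
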